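\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Large capillary--gravity solitary waves]{Stable capillary--gravity solitary waves\\ of arbitrarily large amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By minimizing the energy at fixed momentum over all simply connected fluid domains, we construct solitary waves for the full two-dimensional water wave problem with gravity and surface tension. On deep water there is a conditionally stable set of minimizers for every ratio of energy to momentum between zero and the least linear phase speed. Their surfaces are $C^{1,1}$ curves. Below an explicit energy they are classical solutions. The slow ones are arbitrarily deep, and their surface closes against itself above a bubble of air. This contact is unavoidable, as we show that there are no slow classical solitary waves. In finite depth the construction gives arbitrarily slow solitary waves for every Bond number.
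\end{abstract}
\maketitle

\section{Introduction}
We look for solitary waves on deep water under gravity and surface tension. Choose units in which density, gravity and surface tension equal one. In a frame moving with speed $\nu>0$, the water occupies a domain $\Omega$ in the plane $z=x+iy$, and the normalized stream function satisfies
\begin{equation}\label{eq:psi}
\Delta\psi=0\ \text{ in }\Omega,\qquad \psi=0\ \text{ on }\partial\Omega,\qquad \psi-y\ \text{ bounded}.
\end{equation}
Parametrize the surface by arc length $s$ with the water on the right. Write $z_s=e^{i\theta}$ for the tangent, $n=ie^{i\theta}$ for the outward normal, $\kappa=\theta_s$ for the curvature, and $q=|\nabla\psi|$. Bernoulli's condition is
\begin{equation}\label{eq:bern}
\frac{\nu^2}{2}(q^2-1)+y-\kappa+p=0,
\end{equation}
where $p$ is the pressure applied to the surface from outside. Thus $p=0$ wherever the water borders on air. Linear waves have squared speed $|k|+|k|^{-1}$, so their least speed is $\sqrt2$.

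\subsection{Background}
For model equations, constrained minimization often gives solitary waves of every size. Marstrander \cite{Ma} proved this for dispersive equations with Coifman--Meyer nonlinearities. One motivation was Babenko's equation with surface tension, which is the water wave problem in conformal variables. As explained in the appendix of \cite{Ma}, that equation lies outside the theory: it is not polynomial, and already its quadratic part is of too high order.

For the irrotational water wave problem with surface tension, the existence results for solitary waves that we know of all concern small amplitude. In finite depth we mention \cite{AK,Bu1,Bu3,GW1}. On deep water, where both gravity and surface tension are needed \cite{IT}, small waves were found by Iooss and Kirrmann \cite{IK} and Buffoni \cite{Bu2}. Closest to this paper are the works of Buffoni \cite{Bu1} and Groves and Wahl\'en \cite{GW2}; see also \cite{BW}. They minimize the energy at sufficiently small momentum over graphs in a ball of $H^2(\R)$, and deduce conditional stability.

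Computations go much further. Longuet-Higgins \cite{LH} and Vanden-Broeck and Dias \cite{VD} followed deep-water solitary waves until the trough overhangs and closes over a bubble. Overhanging or touching periodic waves have since been constructed near exact solutions \cite{AAW,CEG,HuW} and with computer assistance \cite{CH}. Large solitary waves are known for pure gravity in finite depth, with or without vorticity \cite{AT,HaW,DPMW}. Our aim is a theory of capillary--gravity solitary waves with no restriction on size.

\subsection{Results}
A \emph{contact point} is a point which the surface passes twice, in opposite directions. There the two sides may push on each other.

\begin{definition}\label{def:wave}
A \emph{solitary wave} of speed $\nu$ is a simply connected domain $\Omega\ne\{y<0\}$ of finite potential energy, containing a lower half-plane, with the following properties. Its boundary curve is locally $C^{1,1}$, and $y,\theta\to0$ as $|s|\to\infty$. The function $q$ is continuous in $s$. Equation \eqref{eq:bern} holds almost everywhere for a bounded $p\ge0$ that vanishes off the contact points and has the same value on their two sides. The wave is \emph{classical} if it has no contact points.
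\end{definition}

A classical wave is a solution in the usual sense. In general the two contact forces cancel. The velocity $v=\nu(-\psi_y,\psi_x)$ and pressure $P=\frac12(\nu^2-|v|^2)-y$ therefore always satisfy
\[
\dv\big(1_\Omega(v\otimes v+PI)\big)+1_\Omega e_2=\kappa n\,ds
\]
as distributions, which is the steady Euler equation with surface tension.

\begin{theorem}[Existence and stability]\label{thm:main}
For every $\lambda\in(0,\sqrt2)$ there is a momentum $\mu_\lambda>0$ at which the energy attains its global minimum, and this minimum equals $\lambda\mu_\lambda$. Every minimizer is a solitary wave, smooth away from its contact points, with speed
\[
\tfrac23\lambda\le\nu\le\lambda .
\]
The set of minimizers is conditionally stable in the sense of Proposition \ref{prop:stab}. The map $\lambda\mapsto\mu_\lambda$ is strictly decreasing, and
\begin{itemize}
\item[(i)] $\mu_\lambda\to0$ as $\lambda\to\sqrt2$, and minimizers of energy at most $\frac9{10}$ are classical;
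\item[(ii)] for small $\lambda$ we have $\mu_\lambda\simeq\lambda^{-3}$, and every minimizer has a trough of depth $\simeq\lambda^{-2}$ and encloses a bubble of air.
\end{itemize}
\end{theorem}

Here $a\lesssim b$ means $a\le Cb$, and $a\simeq b$ means $a\lesssim b\lesssim a$. The contact in (ii) is a feature of the equations and not of the method.

\begin{theorem}[No slow classical waves]\label{thm:slow}
There is $\nu_*>0$ such that every classical solitary wave on deep water has speed at least $\nu_*$.
\end{theorem}

\subsection{Method}
Let $\HH=\{y<0\}$, and extend $\psi=\psi_\Omega$ by zero. The potential energy is $\K=L+V$, where $L$ is the excess length of the surface and $V=\int_{\Omega\triangle\HH}|y|$. Put
\[
u_\Omega=1_\Omega(1-\psi_y,\psi_x),\qquad T(\Omega)=\frac12\int|u_\Omega|^2 .
\]
A state is a domain $\Omega$ with an irrotational velocity field $u\in L^2(\Omega)$. Its energy and momentum are
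\[
\mathcal H=\K(\Omega)+\frac12\int|u|^2,\qquad \mathcal I=\int u\cdot u_\Omega .
\]
For a smooth surface and $u=\nabla\varphi$, the latter is the usual impulse $\int\varphi n_1\,ds$. If $\mathcal I=\mu$, then
\begin{equation}\label{eq:reduce}
\mathcal H=\E_\mu(\Omega)+\frac12\Big\|u-\frac{\mu}{2T}u_\Omega\Big\|_{L^2}^2,\qquad \E_\mu=\K+\frac{\mu^2}{4T}.
\end{equation}
As in \cite{Bu1}, we are led to the problem $\Gamma_\mu=\inf\E_\mu$.

We take the infimum over domains that may overhang, contain slits, and shed drops. This class is closed under limits. The next obstacle is strict subadditivity of $\Gamma_\mu$, which in \cite{Ma} follows from homogeneity and in \cite{GW2} from smallness. We instead work at the first momentum where $\Gamma_\mu/\mu$ takes the value $\lambda$; a device of this kind appears in \cite{BS}. Concentration--compactness \cite{Li} then gives a minimizer (Sections \ref{sec:prelim} and \ref{sec:cc}).

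The main work is to show that this rough minimizer is a wave (Section \ref{sec:reg}). Counting slits twice and proving an interior disc condition are ideas from the theory of elastic free boundaries \cite{BC,CL,FFLM}. There, the tip of a slit can be in equilibrium. Here we exclude tips by using two variations in turn. Removing water gives Bernoulli's condition as an inequality between measures, and hence $q\in L^2_{\rm loc}(ds)$. This makes it profitable to fill in any corner, tip, or point of contact with a drop. Section \ref{sec:est} contains the estimates and completes the proofs.

\subsection{Discussion of the results}
The waves are indexed by $\lambda$. We do not prove that they depend continuously on $\lambda$, or that every momentum or every speed occurs. In particular we do not obtain the limiting wave of \cite{LH}, which touches with $p=0$, nor a classical overhanging wave. The constant $\frac9{10}$ is not sharp. Our bubbles are at atmospheric pressure, in contrast to the pressurized bubbles computed for periodic waves in \cite{VK}.

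\subsection{Finite depth}
On water of depth $h$, that is, of Bond number $h^{-2}$, we require $\psi$ to be harmonic above the bed $y=-h$ and equal to $-h$ on it. The infimum $\nu_h$ of the linear speeds is given by $\nu_h^2=\inf_{k>0}(k+k^{-1})\tanh(hk)$. The following is proved in Section \ref{sec:finite}.

\begin{theorem}\label{thm:finite}
For every $h>0$ there are pairwise distinct solitary waves $(\Omega_\lambda,\nu_\lambda)$, $0<\lambda<\nu_h$, with surfaces above the bed and speeds $0<\nu_\lambda\le\lambda$. Those with $\K\le\frac35$ are classical.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}
In this section we define the admissible domains and estimate $T$ and $\Gamma_\mu$. The classical facts on conformal maps that we use are in \cite{Po}.

\subsection{Geometric setting}
A simply connected domain is \emph{rectifiable} if its Riemann map extends continuously to the closed disc, with values in the sphere, and the resulting boundary curve has finite spherical length. Lengths are measured along this curve, so a slit counts twice. Up to monotone reparametrization, the same curve is given by any homeomorphism of the disc onto the domain that extends continuously. Cutting along crosscuts, gluing and diffeomorphisms therefore act on it in the evident way, and Green's formula holds.

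A \emph{sea} is a rectifiable domain that contains $\{y<-M\}$ and is contained in $\{y<M\}$ for some $M$. Its boundary curve is the \emph{surface}. A \emph{drop} is a bounded rectifiable domain. Let $\Omega$ be a disjoint union of a sea $\Omega_0$ and at most countably many drops, and let $\ell_\Omega$ be the length measure of all the boundary curves. Every vertical line meets the surface, so
\[
e_\Omega(I)=\ell_\Omega(I\times\R)-|I|+\int_{(\Omega\triangle\HH)\cap(I\times\R)}|y|
\]
defines a positive measure on $\R$. Its mass is $\K=L+V$, and we call $\Omega$ a \emph{configuration} if $\K<\infty$. The surface then has only two unbounded ends and runs from $x=-\infty$ to $x=\infty$. It contributes $\int(|dz|-dx)$ to $L$.

Let $m(\Omega)$ be the supremum of $|y|$ on the surface and of the lengths of the drops. Put $\eta(x)=\min\{y:x+iy\notin\Omega\}$. We call $x$ \emph{simple} if the boundary curves meet the vertical line at $x$ exactly once. On such a line $\Omega$ is the ray $y<\eta(x)$. The non-simple points of $I$ have measure at most $\ell_\Omega(I\times\R)-|I|$.

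\begin{lemma}[Heights]\label{lem:height}
We have $m\le1+6\K$. If $e_\Omega([x-1,x+1])\le\eps^3$ with $\eps\le\frac14$, then surface points with abscissa $x$ have $|y|\le8\eps$, and drops meeting the vertical line at $x$ have length at most $\eps^3$.
\end{lemma}

\begin{proof}
For $\eps\le1$, Chebyshev's inequality gives
\begin{equation}\label{eq:good}
\big|\{a\in I: a\text{ is not simple, or }|\eta(a)|>\eps\}\big|\le2\eps^{-2}e_\Omega(I).
\end{equation}
Under the local hypothesis there are thus simple points $a<x<b$ with $|\eta|\le\eps$ and $b-a\le6\eps$. Between them the surface is one arc, of length at most $b-a+e_\Omega([a,b])$. No drop crosses the lines at $a$ and $b$. This proves the local claims. For the first claim take $\eps=1$ and $b-a\le5\K$.
\end{proof}

Let $f:\HH\to\Omega_0$ be a Riemann map fixing $\infty$, with variable $\zeta$ and $\xi=\operatorname{Re}\zeta$. By the Herglotz representation of $m-\im f$, we can scale $\zeta$ so that $\im(f-\zeta)$ is the Poisson integral of the surface height. Set $\psi_\Omega=\im f^{-1}$ on $\Omega_0$ and $\psi_\Omega=0$ elsewhere. Then $\psi_\Omega\le0$, and $|\psi_\Omega-y|\le m$ on $\Omega_0$. Koebe's distortion theorem gives $|f'|\gtrsim|\im\zeta|$ near the real axis, and hence
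\begin{equation}\label{eq:koebe}
|\psi_\Omega(z)|\le C(m)\dist(z,\C\setminus\Omega)^{1/2}\quad\text{when this distance is at most }1.
\end{equation}
By the theorem of F.~and M.~Riesz, $f'$ has nonzero nontangential limits almost everywhere, and $ds=|f'|\,d\xi$. With $q=1/|f'|$, conformal invariance gives
\begin{equation}\label{eq:flux}
\int\nabla\psi_\Omega\cdot\nabla\varphi=\int_{\partial\Omega_0}\varphi\,q\,ds,\qquad\varphi\in H^1\cap C_c(\C).
\end{equation}

Write $D_\Omega(\phi)=\frac12\int|\nabla\phi-1_\Omega e_2|^2$, so that $T(\Omega)=D_\Omega(\psi_\Omega)$. Suppose that $\phi\in H^1_{\rm loc}$ is continuous, vanishes outside $\Omega$, and has $D_\Omega(\phi)<\infty$. Dirichlet's principle for $(y-\phi)\circ f$, together with $\int\phi_y=0$ on each drop, shows that
\begin{equation}\label{eq:dir}
D_\Omega(\phi)=T(\Omega)+\frac12\int|\nabla(\phi-\psi_\Omega)|^2 .
\end{equation}
In particular, for configurations $\Omega'\subset\Omega$ with $|\Omega\setminus\Omega'|<\infty$,
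\begin{equation}\label{eq:comp}
T(\Omega')=T(\Omega)-\frac12|\Omega\setminus\Omega'|+\frac12\int|\nabla(\psi_{\Omega'}-\psi_\Omega)|^2 .
\end{equation}

\subsection{Bounds for the infimum}
The next estimate recovers the linear speed $\sqrt2$ with no assumption on slopes.

\begin{lemma}[Upper bound for $T$]\label{lem:T}
Every configuration satisfies $T\lesssim(1+m)\K$. If $m\le1$, then $2T\le(1+Cm^{1/2})\K$.
\end{lemma}

\begin{proof}
For $0<\delta\le1$, let $g$ be the largest $\delta$-Lipschitz minorant of the lower semicontinuous function $\eta$. On each component $(a,b)$ of the open set $\{g<\eta\}$,
\[
g(x)=\min\big(\eta(a)+\delta(x-a),\ \eta(b)+\delta(b-x)\big).
\]
The points $x+i\eta(x)$ are the ends of disjoint rays in the sea, so they occur along the surface in the order of $x$. The arc between those at $a$ and $b$ passes on or above the apex of this tent, and is therefore at least as long as the tent. Hence $\int(\sqrt{1+g'^2}-1)\,dx\le L$, which gives
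\[
\frac12\int g'^2\le(1+\delta^2)L,\qquad|\{g<\eta\}|\lesssim\delta^{-2}L .
\]
Outside a set of abscissae of measure $\lesssim\delta^{-2}L$, the sets $\Omega$ and $\{y<g\}$ agree. The drops have total area at most $mL$. Thus
\[
|\Omega\setminus\{y<g\}|\lesssim m\delta^{-2}L,\qquad\frac12\int g^2\le V+Cm^2\delta^{-2}L .
\]
Let $M=1+m$. In \eqref{eq:dir}, take $\phi=y-ge^{(y-g)/M}$ for $y<g$ and $\phi=0$ elsewhere. Then
\[
2T\le\frac1{2M}\int g^2+\frac M2\int\Big(1-\frac gM\Big)^2g'^2+Cm\delta^{-2}L .
\]
The choices $\delta=1$ and $\delta=m^{1/4}$ give the two claims.
\end{proof}

\begin{lemma}[Choice of momentum]\label{lem:mu}
For $0<\lambda<\sqrt2$ there is a unique $\mu_\lambda>0$ with
\begin{equation}\label{eq:first}
\Gamma_{\mu_\lambda}=\lambda\mu_\lambda,\qquad\Gamma_\mu>\lambda\mu\quad\text{for }0<\mu<\mu_\lambda .
\end{equation}
It is strictly decreasing in $\lambda$, satisfies $\mu_\lambda\lesssim\lambda^{-3}$, and tends to $0$ as $\lambda\to\sqrt2$.
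\end{lemma}

\begin{proof}
The function $\Gamma_\mu$ is concave in $\mu^2$, hence continuous. The half-plane with a vertical slit of depth $D$ has $\K=2D$, and $T$ is a positive multiple of $D^2$. Taking $D=\mu^{2/3}$ gives $\Gamma_\mu\lesssim\mu^{2/3}$. So $\Gamma_\mu/\mu\to0$ as $\mu\to\infty$, while near minimizers have $\K\to0$ as $\mu\to0$. Since
\begin{equation}\label{eq:amgm}
\E_\mu\ge\mu\sqrt{\K/T},
\end{equation}
Lemmas \ref{lem:height} and \ref{lem:T} give $\liminf_{\mu\to0}\Gamma_\mu/\mu\ge\sqrt2$. All claims but the last follow.

Equality holds in \eqref{eq:amgm} at $\mu=2\sqrt{\K T}$. It therefore remains to find seas with $\K<2T$ and $\K$ arbitrarily small. If the surface height $w(\xi)$ is small and smooth, then $f'=1+|D|w+iw'$ on $\R$, and
\[
T=\frac12\int w|D|w,\qquad\K=\int\Big(|f'|-1-|D|w+\frac12w^2(1+|D|w)\Big).
\]
Up to terms of fifth order, $\K-2T$ equals
\[
\frac12\int(w-|D|w)^2+\frac12\int(w^2-w'^2)|D|w+\int\Big(\frac12w'^2(|D|w)^2-\frac18w'^4\Big).
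\]
Let $a\ne0$ be a real Schwartz function with compactly supported Fourier transform. Take $w=\eps a(\delta\xi)\cos\xi-\frac12\eps^2a(\delta\xi)^2$ with $\delta=\eps^{3/2}$. Then $\K\simeq\eps^{1/2}$, and
\[
\K-2T=\delta^{-1}\eps^4\Big(\frac18-\frac14+\frac1{64}+o(1)\Big)\int a^4<0 .\qedhere
\]
\end{proof}

\section{Concentration--compactness}\label{sec:cc}
We write $\Omega_n\to\Omega$ if the distance functions to the complements converge locally uniformly. Subsequences are not relabelled.

\subsection{Limits of configurations}
\begin{lemma}\label{lem:limit}
If $\K(\Omega_n)$ is bounded, a subsequence converges to a configuration $\Omega$. Moreover $\ell_\Omega(U)\le\liminf\ell_{\Omega_n}(U)$ for open $U$, and the area of $\Omega_n\triangle\Omega$ in each strip $|x|<R$ tends to zero.
\end{lemma}

\begin{proof}
The heights $m(\Omega_n)$ are bounded by some $M$, so a subsequence converges to an open set $\Omega$. Fix a base point in each component $\omega$ of $\Omega$. Then $\omega$ is the Carath\'eodory kernel of the components $\omega_n$ of $\Omega_n$ containing that point, and the normalized Riemann maps $g_n$ from the disc converge locally uniformly. We may assume that the $\omega_n$ are all drops or all seas. In the second case compose with $z\mapsto1/(z-i(M+1))$. In both cases the maps are then bounded, with derivatives bounded in the Hardy space $H^1$. So $\omega$ is rectifiable. By Helly's theorem the boundary values converge almost everywhere, and inscribing polygons shows that the length in $U$ is lower semicontinuous on each arc of the circle.

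Two components of $\Omega$ may arise from the same $\omega_n$. Their maps $g_n$ then differ by automorphisms $\tau_n$ of the disc with $|\tau_n(0)|\to1$. Along a subsequence, $\tau_n$ tends to a boundary point, uniformly away from one point of the circle. Given finitely many components, we can therefore delete arbitrarily short arcs from their circles so that the remaining arcs describe disjoint parts of the boundary curves of $\Omega_n$. This proves the inequality for $\ell_\Omega$.

In particular $\ell_\Omega(\{|x|<R\})\le2R+C$. The component containing $\{y<-M\}$ is a sea and accounts for $2R$. The others have finite length and are drops.

Compact subsets of $\Omega$ eventually lie in $\Omega_n$. In a bounded region, $\Omega_n\setminus\Omega$ eventually lies within distance $\eps$ of the complement of $\Omega_n$. That part of $\Omega_n$ has area $\lesssim\eps$: use a covering argument for the components of length at least $\eps$, and the isoperimetric inequality for the rest. The area above height $H$ is at most $V/H$. So the areas converge, and $V(\Omega)<\infty$ by Fatou's lemma.
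\end{proof}

The functional $T$ is nonlocal, and the next lemma is what allows us to split it.

\begin{lemma}[Splitting]\label{lem:split}
Let $\Omega_n\to\Omega$ be as in Lemma \ref{lem:limit}. Let $\tilde\Omega_n$ be configurations with bounded $\K$ that agree with $\Omega_n$ in $|x|\ge R$, for a fixed $R$. Then
\[
T(\Omega_n)\le T(\Omega)+T(\tilde\Omega_n)+o(1).
\]
\end{lemma}

\begin{proof}
For any of these configurations put $g=\psi-\min(y,0)$. This function is uniformly bounded. On a simple line it differs by at most $|\eta|$ from $\psi-\min(y-\eta,0)$, which vanishes for $y\ge\eta$ and has $y$-derivative $\psi_y-1$ below. Hardy's inequality on the simple lines, and the bound on the measure of the others, give
\[
\int\frac{g^2}{1+y^2}\le C .
\]
Given $\eps>0$, choose $\chi(y)\in[0,1]$ with $\chi=1$ for $y\ge-M$, $\chi=0$ far below, and $|\chi'|\le\eps(1+y^2)^{-1/2}$. Here $M$ bounds all the heights. Replace $\psi$ by $\phi=\min(y,0)+\chi g\le0$. This increases $D$ by at most $C\eps$, and now $\|\phi-\min(y,0)\|_{L^2}\le C_\eps$.

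Let $\phi$ and $\tilde\phi_n$ be these functions for $\Omega$ and $\tilde\Omega_n$. Let $\vartheta(x)$ decrease linearly from $1$ at $|x|\le R$ to $0$ at $|x|\ge R+l$, and put $\phi_n=\vartheta\phi+(1-\vartheta)\tilde\phi_n$. By convexity and the convergence of areas,
\[
D_{\Omega_n}(\phi_n)\le T(\Omega)+T(\tilde\Omega_n)+C\eps+C_\eps l^{-1}+o(1).
\]
Outside $\Omega_n$ we have $\phi_n=\vartheta\psi_\Omega$. There it vanishes off a fixed compact set and is bounded in modulus by some $\sigma_n\to0$. Take a cutoff $\vartheta_1\ge0$ equal to one on that set. Then $\phi_n^*=\min(\phi_n+\sigma_n\vartheta_1,0)$ vanishes outside $\Omega_n$. We have $|\nabla\phi_n^*|\le|\nabla\phi_n|+\sigma_n|\nabla\vartheta_1|$ and
\[
\int_{\Omega_n}\partial_y(\phi_n^*-\phi_n)=\int_{\Omega\setminus\Omega_n}\vartheta\,\partial_y\psi_\Omega\to0 .
\]
Hence $D_{\Omega_n}(\phi_n^*)\le D_{\Omega_n}(\phi_n)+o(1)$. Apply \eqref{eq:dir}, and let $n\to\infty$, $l\to\infty$ and $\eps\to0$ in this order.
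\end{proof}

\subsection{Existence of minimizers}
\begin{proposition}\label{prop:exist}
Let $\mu=\mu_\lambda$. Up to subsequences and horizontal translations, every minimizing sequence for $\Gamma_\mu$ converges to a minimizer $\Omega$, with $\K(\Omega_n)\to\K(\Omega)$ and $T(\Omega_n)\to T(\Omega)$.
\end{proposition}

\begin{proof}
Write $e_n=e_{\Omega_n}$. We may assume that $\K(\Omega_n)\to k$ and $T(\Omega_n)\to t\in(0,\infty)$.

\emph{Excluding vanishing.} If $\sup_xe_n([x,x+1])\to0$, then $m(\Omega_n)\to0$. Lemma \ref{lem:T} and \eqref{eq:amgm} would give $\lambda\ge\sqrt2$. After translation we may thus assume that $e_n$ converges vaguely to a measure of mass $k_1\in(0,k]$, and that $\Omega_n\to\Omega$. By Lemma \ref{lem:limit}, $\K(\Omega)\le k_1$.

\emph{Excluding dichotomy.} Fix $\eps>0$. For $R$ large and then $n$ large, \eqref{eq:good} gives simple points $a_n\in[-R,1-R]$ and $b_n\in[R-1,R]$ at which $|\eta|\le\eps$. Let $\tilde\Omega_n$ be obtained from $\Omega_n$ by substituting $\HH$ between these lines. This creates two vertical boundary segments, each of length at most $\eps$. So for large $R$,
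\[
\limsup\K(\tilde\Omega_n)\le k-k_1+3\eps .
\]
With $t_1=\min(T(\Omega),t)$, Lemma \ref{lem:split} gives $\liminf T(\tilde\Omega_n)\ge t-t_1$. Put $\mu_1=\mu t_1/t$, $\mu_2=\mu-\mu_1$ and $\Gamma_0=0$. Using $\Omega$ and $\tilde\Omega_n$ as competitors and letting $\eps\to0$, we find
\[
\Gamma_{\mu_1}\le k_1+\frac{\mu\mu_1}{4t},\qquad\Gamma_{\mu_2}\le k-k_1+\frac{\mu\mu_2}{4t}.
\]
The right-hand sides add up to $\lambda\mu$. So $0<\mu_1<\mu$ contradicts \eqref{eq:first}, and $\mu_1=0$ gives the contradiction $\Gamma_\mu\le\Gamma_\mu-k_1$. Hence $T(\Omega)\ge t$. Since also $\K(\Omega)\le k$, both are equalities and $\Omega$ is a minimizer.
\end{proof}

\section{Regularity and stability of minimizers}\label{sec:reg}
Let $\Omega$ minimize $\E_\mu$, and put $\nu=\mu/(2T(\Omega))$ and $\gamma=\nu^2/2$. For regularity we use minimality only in the form
\begin{equation}\label{eq:min}
\K(\Omega')-\K(\Omega)\ge G\big(T(\Omega')-T(\Omega)\big)
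\end{equation}
for all configurations $\Omega'$, where $G$ is nondecreasing, $G(0)=0$ and $G'(0)=\nu^2>0$.

\subsection{Removing water}
By \eqref{eq:comp} and \eqref{eq:min}, there is $\Lambda>0$ such that
\begin{equation}\label{eq:quasi}
L(\Omega)-L(\Omega')\le\Lambda|\Omega\setminus\Omega'|
\end{equation}
whenever $\Omega'\subset\Omega$ and the removed set has small area and lies in $y>-m-1$. By the isoperimetric inequality, drops cannot then be arbitrarily short. So there are finitely many.

\begin{lemma}[Interior discs]\label{lem:disc}
There is $\rho_0>0$ such that no open disc in $\Omega$ of radius at most $\rho_0$ has two boundary points outside $\Omega$.
\end{lemma}

\begin{proof}
A sufficiently short crosscut of a component cuts off a piece of small diameter, uniformly in its position. In a bounded region this holds because short crosscuts have small preimages under the Riemann map, which is uniformly continuous there. Far out, the arc of the surface between the endpoints is no longer than their distance plus a tail of $\int(|dz|-dx)$.

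Suppose that a small disc $B\subset\Omega$ has two such boundary points. Their chord cuts off a small piece. Join the two points by the short circular arc $\sigma$ of radius $r=1/(4\Lambda)$ that bulges into this piece. It lies in $B$. Let $z_0$ be its centre and $W\neq\emptyset$ the part of the piece beyond $\sigma$. The unit field $(z-z_0)/|z-z_0|$ has divergence at least $1/(2r)=2\Lambda$ in $W$, and on $\sigma$ it is the inward normal of $W$. Green's formula gives
\[
2\Lambda|W|\le L(\Omega)-L\big(\Omega\setminus(W\cup\sigma)\big),
\]
which contradicts \eqref{eq:quasi}.
\end{proof}

Thus $\C\setminus\Omega$ has reach at least $\rho_0$. We recall what this implies \cite[Theorem 4.8]{Fe}. The distance $\varrho$ to $\C\setminus\Omega$ is locally $C^{1,1}$ in the collar $\{0<\varrho<\rho_0\}$. The collar is the disjoint union of normal segments of length $\rho_0$. The directions of the segments issuing from a given boundary point are the unit vectors of a closed convex cone.

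Fix $\rho=\rho_0/2$. Sliding along normals is a deformation retraction of each component onto its part in $\{\varrho\ge\rho\}$, which is therefore simply connected. Far out, the surface lies near $y=0$ by Lemma \ref{lem:height}, so the interior discs force the normals to be nearly vertical. It follows that the level set $\{\varrho=\rho\}$ consists of one simple curve in each component. Parametrize it by arc length $\tau$, with locally Lipschitz tangent angle $\theta(\tau)$. In the sea, the theorem of turning tangents lets us take $\theta\to0$ at both ends.

The nearest point $z(\tau)$ traces the boundary curve, and $(\tau,t)\mapsto z(\tau)-tn(\tau)$ parametrizes the collar homeomorphically. Here $z_\tau=s_\tau e^{i\theta}$ with $s_\tau=1-\rho\theta_\tau$, and the area element is $s_\tau+t\theta_\tau\ge0$ for $0\le t\le\rho_0$. Hence $s$ is arc length on the boundary, and as a function of $s$ the angle has locally bounded variation, with
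\begin{equation}\label{eq:semi}
d\theta\ge-\rho_0^{-1}ds .
\end{equation}

The complement of $\Omega$ has no isolated points. The normals at a boundary point are therefore a single vector, an arc of angle $\alpha\in(0,\pi]$, or two opposite vectors. In the second case $\theta$ jumps by $\alpha$, and we speak of a \emph{corner}. This includes cusps and tips of slits. The third case is a contact point. In these two cases there are orthonormal coordinates $(a,b)$ centred at the point in which the complement of $\Omega$ is locally
\begin{equation}\label{eq:local}
\{g_-(a)\le b\le g_+(a)\},
\end{equation}
with $g_\pm$ Lipschitz. At a corner, $a\ge0$ and $g_\pm'\to\pm\cot(\alpha/2)$ as $a\to0$. At a contact point, $a$ has either sign and $g_\pm'\to0$.

\begin{lemma}[Bernoulli's inequality]\label{lem:ineq}
On the surface, $q\in L^2_{\rm loc}(ds)$, and
\[
\varpi=d\theta-\big(y+\gamma(q^2-1)\big)ds
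\]
is a nonnegative measure.
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_c^1$ be a function of $s$. Remove from each normal segment an initial part of length $t\varphi$. The new surface $z-t\varphi n$ has speed
\[
\big((s_\tau+t\varphi\theta_\tau)^2+t^2\varphi_s^2s_\tau^2\big)^{1/2}\le s_\tau+t\varphi\theta_\tau+Ct^2s_\tau ,
\]
since $s_\tau+t\varphi\theta_\tau\ge s_\tau/2$ for small $t$. So $\K$ increases by at most $t\int\varphi\,(d\theta-y\,ds)+O(t^2)$. By \eqref{eq:comp}, $T$ increases by at least the integral of $\frac12(|\nabla\psi|^2-1)$ over the removed set. Along almost every normal, $|\nabla\psi|\to q$. For each $N$, the increase in $T$ is therefore at least $\frac t2\int\varphi(\min(q^2,N)-1)\,ds+o(t)$. Insert this in \eqref{eq:min}, let $t\to0$, and then let $N\to\infty$.
\end{proof}

\subsection{Adding water}
\begin{lemma}\label{lem:fill}
The minimizer has no corners and no drops.
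\end{lemma}

\begin{proof}
Consider a corner, or a contact point of two different components. Add to $\Omega$ the part of \eqref{eq:local} where $|a|<\eps$. This blunts the corner, or joins two simply connected domains by one bridge, so the result $\Omega_\eps$ is a configuration. The length decreases by $2\eps\tan(\alpha/4)+o(\eps)$ in the first case and by $4\eps+o(\eps)$ in the second. The change in $V$ is $O(\eps^2)$.

The function $\psi_\Omega-\psi_{\Omega_\eps}$ is bounded, has finite Dirichlet integral, and vanishes outside $\Omega_\eps$. After a cutoff at infinity, use it in \eqref{eq:flux} for both domains. With \eqref{eq:comp} this gives
\[
2T(\Omega)-2T(\Omega_\eps)\le\int|\nabla(\psi_\Omega-\psi_{\Omega_\eps})|^2=\int_{S_\eps}|\psi_{\Omega_\eps}|\,q\,ds ,
\]
where $S_\eps$ is the submerged part of the old surface. Its length is $O(\eps)$, and $|\psi_{\Omega_\eps}|\lesssim\eps^{1/2}$ on it by \eqref{eq:koebe}. By Cauchy--Schwarz and Lemma \ref{lem:ineq}, the last integral is at most
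\[
C\eps\Big(\int_{S_\eps}q^2\,ds\Big)^{1/2}=o(\eps).
\]
This contradicts \eqref{eq:min} for small $\eps$.

So there are no corners, and the finitely many components have disjoint closures. A drop could then be moved slightly downward, which lowers $V$ and leaves $L$ and $T$ unchanged. Hence there are none.
\end{proof}

\subsection{The Euler--Lagrange equation}
\begin{proposition}\label{prop:wave}
The minimizer is a solitary wave of speed $\nu$. Its surface is smooth away from contact points. If it has a contact point, it encloses a bubble of air.
\end{proposition}

\begin{proof}
The angle $\theta$ is now continuous. By Lindel\"of's theorem, which is local, $\arg f'$ is continuous up to $\R$. By Zygmund's theorem on conjugate functions, $f'$ and $1/f'$ then belong locally to every Hardy space $H^r$, $r<\infty$.

Deform $\Omega$ by $\mathrm{id}+t\,\Xi$, where $\Xi$ is smooth with compact support, and put $\Psi=y-\psi$. After a change of variables in \eqref{eq:dir}, $T$ is the minimum of a coercive quadratic functional that depends smoothly on $t$. Its derivative at $t=0$ is
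\begin{equation}\label{eq:had}
\int_\Omega\Big(\frac12|\nabla\Psi|^2\dv\Xi-\nabla\Psi\cdot(\nabla\Xi)\nabla\Psi+\nabla\Psi\cdot\nabla\Xi_2\Big)=\frac12\int(1-q^2)\,\Xi\cdot n\,ds .
\end{equation}
The equality follows by integrating by parts over $\{\psi<-\eps\}$ and letting $\eps\to0$, since $\nabla\Psi=e_2-qn$ on the surface. The derivative of $\K$ is $\int\Xi\cdot n\,(y\,ds-d\theta)$. Thus \eqref{eq:min} gives
\[
\int\Xi\cdot n\,d\varpi=0\qquad\text{for all }\Xi .
\]
It follows that $\varpi$ vanishes off the contact set, and that the two sides of this set carry the same measure. The contact set is compact, because $\theta\to0$ at infinity.

Near a contact point, \eqref{eq:semi} says that $g_-''\ge-C$ and $g_+''\le C$. The gap $g=g_+-g_-\ge0$ thus has $g''\le2C$, and so $|g'(a)|\lesssim|a-a_0|$ for each zero $a_0$ of $g$. The positive measure $2C\,da-g''$ therefore has bounded upper density on $\{g=0\}$, and is absolutely continuous on that set. Since $g'=0$ there, $g''$ restricted to $\{g=0\}$ is zero. In other words, the measures $d\theta$ of the two sides cancel on the contact set. Adding the two expressions for $\varpi$, we find $\varpi=p\,ds$ with
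\[
0\le p=\gamma-y-\frac\gamma2(q_+^2+q_-^2)\le\gamma-y
\]
on the contact set, where $q_\pm$ are the values on its two sides. This proves \eqref{eq:bern}.

In the conformal variable, \eqref{eq:bern} reads $\theta_\xi=(y+p-\gamma)|f'|+\gamma/|f'|$, which lies in every $L^r_{\rm loc}$. So $\theta$ is locally H\"older continuous, and by Privalov's theorem so is $\log f'$. Hence $q$ is continuous and $\kappa$ is locally bounded. Where $p=0$, repeating the argument gives smoothness.

If there is contact, choose $s_1<s_2$ with $z(s_1)=z(s_2)$ and $s_2-s_1$ minimal. The arc between is a Jordan curve. Its interior contains no water, because $\Omega$ is connected and unbounded.
\end{proof}

\subsection{Stability}
Let $\mathcal D_\lambda$ be the set of states $(\Omega,\nu u_\Omega)$ with $\Omega$ a minimizer at $\mu_\lambda$. For states whose domains are seas, with velocities extended by zero, we use the distance
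\[
d_H(\partial\Omega,\partial\Omega')+|L(\Omega)-L(\Omega')|+\int_{\Omega\triangle\Omega'}|y|+\|u-u'\|_{L^2(\C)},
\]
where $d_H$ is the Hausdorff distance.

\begin{proposition}[Conditional stability]\label{prop:stab}
For every $\eps>0$ there is $\delta>0$ with the following property. A flow that starts within $\delta$ of $\mathcal D_\lambda$ stays within $\eps$ of $\mathcal D_\lambda$ for as long as it exists, occupies a sea, and conserves $\mathcal H$ and $\mathcal I$.
\end{proposition}

\begin{proof}
Suppose that seas $\Omega_n$ with bounded $\K$ converge to a sea $\Omega$. By \eqref{eq:koebe} and uniqueness for \eqref{eq:psi}, their stream functions converge locally uniformly. So $u_{\Omega_n}$ is bounded in $L^2$ and tends to $u_\Omega$ locally uniformly in $\Omega$. It follows that $\mathcal I$, like $\mathcal H$, is continuous for the above distance.

It therefore suffices to show that states with $(\mathcal H,\mathcal I)\to(\lambda\mu_\lambda,\mu_\lambda)$ converge to a point of $\mathcal D_\lambda$, up to subsequences and translations. By \eqref{eq:reduce}, their domains form a minimizing sequence. Let $\Omega$ be the limit from Proposition \ref{prop:exist}, which is a sea by Lemma \ref{lem:fill}. Since $T$ converges, $u_{\Omega_n}\to u_\Omega$ in $L^2$. Then \eqref{eq:reduce} gives $u_n\to\nu u_\Omega$.

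Since $\K$ converges, no mass is lost in the lower semicontinuity of Lemma \ref{lem:limit}. Hence $L(\Omega_n)\to L(\Omega)$, $\int_{\Omega_n\triangle\Omega}|y|\to0$, the measures $e_n$ are tight, and $\ell_{\Omega_n}\to\ell_\Omega$ vaguely. Points of $\partial\Omega_n$ cannot accumulate off $\partial\Omega$, as this would leave extra length in the limit. Every point of $\partial\Omega$ is a limit of points of $\partial\Omega_n$. Far out, all the surfaces are close to $y=0$ by Lemma \ref{lem:height}. Thus $d_H(\partial\Omega_n,\partial\Omega)\to0$.
\end{proof}

\section{Estimates for small and large solutions}\label{sec:est}
The three lemmas of this section hold for all solitary waves, minimizing or not. We keep $\gamma=\nu^2/2$ and let $d=-\inf y\ge0$ be the depth of the trough. A highest point of the surface is not a contact point and has $\kappa\le0$. So \eqref{eq:bern} gives $y\le\gamma$ on the surface.

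\begin{lemma}[Virial identity]\label{lem:virial}
Every solitary wave satisfies $L+3V=2\nu^2T$. In particular $\K\le2\nu^2T$.
\end{lemma}

\begin{proof}
Multiply \eqref{eq:bern} by $\Xi\cdot n$, where $\Xi=\vartheta(z/R)z$ and $\vartheta$ is a cutoff equal to one near the origin. Integrate, and let $R\to\infty$. The terms with $p$ cancel. Further,
\[
-\int\kappa\,\Xi\cdot n\,ds=\int\partial_s\Xi\cdot(z_s-e_1)\,ds\to L,
\]
and $\int y\,\Xi\cdot n\,ds=\int(1_\Omega-1_\HH)\dv(y\,\Xi)\to3V$. On the left of \eqref{eq:had}, the first two terms cancel where $\Xi=z$, so their sum tends to zero. In the third we may replace $\Xi_2=\vartheta y$ by $\vartheta\Psi$, which has the same boundary values. As $\Psi$ is bounded, this term tends to $2T$.
\end{proof}

\begin{lemma}[The cost of contact]\label{lem:cost}
A solitary wave with $\nu\le\sqrt2$ and a contact point has $\K>\frac35$.
\end{lemma}

\begin{proof}
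The range of $\theta$ is an interval of length at least $\pi$. Since $\theta$ starts and ends at zero, it passes downward through every interior value. By \eqref{eq:bern}, $-\theta_s\le\gamma-y\le1+d$. Therefore
\[
(1+d)L\ge\int(1-\cos\theta)\max(-\theta_s,0)\,ds\ge\pi-2,
\]
which gives $L>0.63$ if $d\le\frac45$. Otherwise put $\hat y=\min(|y|,2)$. Green's formula gives $V\ge\frac12\int\hat y^2\cos\theta\,ds$. By Cauchy--Schwarz,
\begin{align*}
\K&\ge\int\Big(1-\big(1-\tfrac12\hat y^2\big)\cos\theta\Big)ds\ge\int\hat y\sqrt{1-\hat y^2/4}\;|\sin\theta|\,ds\\
&\ge2\int_0^{4/5}t\sqrt{1-t^2/4}\,dt>0.61 .\qedhere
\end{align*}
\end{proof}

The function $F$ in the next proof is a conformal version of the flow force function, as used for gravity waves in \cite{KLW}.

\begin{lemma}[Depth of classical waves]\label{lem:depth}
There is an absolute constant $d_0$ such that every classical solitary wave with $\nu\le\sqrt2$ has $d\le d_0$.
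\end{lemma}

\begin{proof}
Assume $d\ge1$, so that $m=d$, and write $t=|\im\zeta|$. Since $|\im(f-\zeta)|\le d$, we have $|f'-1|\lesssim d/t$. By Koebe's distortion theorem, $|f'|\simeq1$ for $t\ge d$. Hence
\[
F(\zeta)=\int_{-i\infty}^\zeta\frac{(f'-1)^2}{f'}\qquad\text{satisfies}\qquad|F|\lesssim\frac{d^2}{t}\quad\text{for }t\ge d,
\]
with an absolute constant. After an inversion the surface is a $C^1$ Jordan curve, so $\arg f'$ is uniformly continuous by Lindel\"of's theorem. Thus $|f'|^{\pm1}=O(t^{-1/2})$ as $t\to0$, uniformly in $\xi$, and $F$ is bounded.

On the real axis, $\im F'=(1-q^2)y_\xi$. Equation \eqref{eq:bern} with $p=0$ therefore integrates to
\[
\gamma\im F=\tfrac12y^2+\cos\theta-1 .
\]
The constant of integration is as stated because $y,\theta\to0$ at $\pm\infty$ and $F\to0$ at $-i\infty$.

Let $z_0$ lie at distance $d$ below a lowest point of the surface. There $t=|\psi(z_0)|\ge d$. The surface contains an arc from that lowest point to the level $-d/2$. By Beurling's estimate and Harnack's inequality, the part of the surface below this level has harmonic measure at least an absolute $c_0>0$, seen from $z_0$. Poisson's formula at $f^{-1}(z_0)$ now gives
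\[
\tfrac18c_0d^2-2\le\gamma\im F\lesssim d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}]
We may assume $\nu\le\sqrt2$. Then $m\le\max(1,d_0)$, and Lemmas \ref{lem:virial} and \ref{lem:T} give $0<\K\le2\nu^2T\lesssim\nu^2\K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence, regularity and stability are Propositions \ref{prop:exist}, \ref{prop:wave} and \ref{prop:stab}. Let $\Omega$ be a minimizer at $\mu=\mu_\lambda$. By \eqref{eq:first}, $\E_{\mu'}(\Omega)>\lambda\mu'$ for $\mu'<\mu$, with equality at $\mu$. Differentiating at $\mu$ gives $\nu\le\lambda$. Next,
\[
2\lambda\nu T=\lambda\mu=\K+\nu^2T .
\]
With Lemma \ref{lem:virial} this gives $\nu\ge\frac23\lambda$ and $\K\le\frac23\lambda\mu$. Part (i) follows from Lemmas \ref{lem:mu} and \ref{lem:cost}.

By \eqref{eq:amgm} and Lemmas \ref{lem:height}, \ref{lem:T} and \ref{lem:mu},
\[
\lambda^{-2}\le T/\K\lesssim1+m\lesssim1+\lambda\mu\lesssim\lambda^{-2}.
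\]
For small $\lambda$ we conclude that $d=m\simeq\lambda^{-2}$ and $\mu\simeq\lambda^{-3}$. If $\lambda<\nu_*$, the wave has a contact point by Theorem \ref{thm:slow}, and hence a bubble.
\end{proof}

\section{Water of finite depth}\label{sec:finite}
We prove Theorem \ref{thm:finite} by going through the steps that change. We keep the configurations of Section \ref{sec:prelim}, but require the surface to stay at a positive distance above $y=-h$. Let $\psi_\Omega$ be the finite-depth stream function, extended by $y$ below the bed. Then \eqref{eq:dir} holds for test functions equal to $y$ below the bed, and \eqref{eq:comp} is unchanged.

\emph{Bounds for $T$.} In the proof of Lemma \ref{lem:T}, let $W$ be the harmonic extension of $g$ to $-h<y<0$ that vanishes on the bed. Use the test function
\[
\phi=y-W\Big(x,\frac{h(y-g)}{h+g}\Big),\qquad-h<y<g .
\]
Since $\int|\nabla W|^2=\int k\coth(hk)|\hat g|^2\,dk\le\nu_h^{-2}\int(g^2+g'^2)$, we get
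\[
\nu_h^2T\le(1+o(1))\K\qquad\text{as }m\to0 .
\]
The same function bounds $T$ in terms of $\K$ and the distance $b$ from the surface to the bed.

Conversely, $T\to\infty$ uniformly as $b\to0$. Indeed, each circle of radius $r\in(b,h/4)$ about a lowest surface point meets the bed, where $y-\psi=0$, and the surface, where $y-\psi\le-h/2$. Integrating over these circles gives $T\gtrsim\log(1/b)-C$. We also note that the dilates satisfy $T_h(\sigma\Omega)=\sigma^2T_{h/\sigma}(\Omega)$, where the index is the depth. By stretching a layer next to the bed, one sees that this is locally Lipschitz in $\sigma\in(0,1]$.

\emph{The functional.} With the functional \eqref{eq:reduce}, a minimizing sequence might reach the bed. We use instead
\[
\E_\mu=\K+\mu\,\Phi(T/\mu),\qquad\Phi(r)=\frac{\max(1-r,0)^2}{r}.
\]
Put $\beta(c)=\min_r(c^2r+\Phi(r))=2(\sqrt{1+c^2}-1)$. In place of \eqref{eq:amgm} we have $\E_\mu\ge\mu\,\beta(\sqrt{\K/T})$. Vertical slits show that $\Gamma_\mu\le2h$ and that $\Gamma_\mu\to0$ as $\mu\to0$. For near minimizers $T$ is bounded below, locally uniformly in $\mu$, so $\Gamma_\mu$ is continuous. As in Lemma \ref{lem:mu}, for $0<\lambda<\nu_h$ there is a first $\mu=\mu_\lambda>0$ with $\Gamma_\mu=\beta(\lambda)\mu$.

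\emph{Existence.} Shrinking a configuration lowers $\K$, so there is a minimizing sequence with $T\le\mu$. It stays at a fixed distance from the bed. Lemma \ref{lem:split} applies, without the cutoff $\chi$. So does the existence proof in Proposition \ref{prop:exist}, with $\mu_j\Phi(t/\mu)$ in place of $\mu\mu_j/(4t)$. This gives a minimizer $\Omega$.

It has $T<\mu$. Otherwise, shrinking by the factor $1-\eps$ would lower $\K$ by a multiple of $\eps$ and raise the second term by only $O(\eps^2)$. Hence \eqref{eq:min} holds with $\nu^2=-\Phi'(T/\mu)>0$. We have $\partial_\mu\E_\mu(\Omega)=\beta(\nu)$, and the choice of $\mu_\lambda$ gives $\nu\le\lambda$ as before. The pair $(\Omega,\nu)$ determines $\mu$ and then $\lambda$, so different values of $\lambda$ give different waves.

\emph{Regularity.} All variations in Section \ref{sec:reg} can be taken above the bed. By the maximum principle, $|\psi_\Omega|$ is at most a constant times the modulus of the deep-water stream function of the same sea, so \eqref{eq:koebe} holds. With the same Riemann map $f$, the function $\psi_\Omega\circ f$ is negative and harmonic near the real axis and vanishes on it. By reflection and Hopf's lemma, $q=j(\xi)/|f'|$ with $j$ smooth and positive. Formula \eqref{eq:flux} holds for test functions vanishing below the bed. With these changes, Lemmas \ref{lem:disc}--\ref{lem:fill} and Proposition \ref{prop:wave} hold with the same proofs. Finally $\nu_h<\sqrt2$, so Lemma \ref{lem:cost} applies. This proves Theorem \ref{thm:finite}.

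\end{document}
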